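# Sharpness of the phase transition for the continuum Φ⁴₂ and Φ⁴₃ models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuum $\Phi^4_d$ models, $d=2,3$, have no intermediate phase. Below the mass at which the susceptibility diverges there is spontaneous magnetisation and long-range order. In the same range the infinite-volume dynamics has two ergodic invariant measures with opposite magnetisation, as conjectured for $d=2$ by Bauerschmidt, Dagallier and Weber. We also prove that the lattice critical points converge to the continuum one. This identifies the first non-perturbative term in the critical curve of the weakly coupled lattice model.

## 1. Introduction

### 1.1 The model

Fix $d\in\{2,3\}$ and $\lambda>0$. Let $\varepsilon=1/n$ with $n\ge6$, let $L\in\mathbb N$, and put $\Lambda=(\varepsilon\mathbb Z/L\mathbb Z)^d$. On a lattice, $\int$ means $\varepsilon^d\sum$ and $\Delta$ is the nearest-neighbour Laplacian. The lattice measure $\langle\cdot\rangle$ is proportional to $e^{-H}d\varphi$, where

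$$H=\int_\Lambda\Big[\tfrac12\varphi(-\Delta\varphi)+\tfrac\lambda4\varphi^4+\tfrac12(\mu+a_\varepsilon)\varphi^2-h\varphi\Big],\qquad a_\varepsilon=-3\lambda C_1^\varepsilon(0)+6\lambda^2\mathbf 1_{d=3}\int (C_1^\varepsilon)^3 .$$

Here $C^\varepsilon_t$ is the kernel of $(-\Delta+t)^{-1}$ on $\varepsilon\mathbb Z^d$. For $h=0$, the limit $\varepsilon\to0$ is the $\Phi^4_d$ measure $\nu_L$ on the torus of side $L$. With $X=\int\varphi$, define

$$\chi_L(\mu)=\frac{\nu_L[X^2]}{L^d},\qquad M_L(\mu,h)=\frac{\nu_L[Xe^{hX}]}{L^d\,\nu_L[e^{hX}]},\qquad \chi=\sup_L\chi_L,\qquad \mu_c=\inf\{\mu:\chi(\mu)<\infty\}.$$

The dynamical $\Phi^4_d$ model is the limit of

$$\partial_t\varphi=\Delta\varphi-\lambda\varphi^3-(\mu+a_\varepsilon)\varphi+\sqrt2\,\xi ,\tag{1}$$

where $\xi$ is space-time white noise.

### 1.2 Previous results

The susceptibility is finite for large $\mu$ [BFS]. There is long-range order for *sufficiently negative* $\mu$, by Glimm–Jaffe–Spencer [GJS] for $d=2$, and by Fröhlich–Simon–Spencer [FSS] and Chandra–Gunaratnam–Weber [CGW] for $d=3$. Hence $\mu_c$ is finite.

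The approach to the critical point from the massive side was studied in [GJ, MR]. Bauerschmidt and Dagallier [BD] proved a uniform log-Sobolev inequality whenever the susceptibility is bounded. The dynamics on $\mathbb R^d$ has a unique invariant measure for all $\mu>\mu_c$ if $d=2$ [BDW], and at sufficiently high temperature if $d=3$ [DHYZ].

At fixed lattice spacing the transition is sharp, by Aizenman–Barsky–Fernández [ABF]; see [PV] for a recent extension to other lattice models. The continuum problem is posed in [BDW, §1]:

> "For $\mu<\mu_c$ we expect there are two ergodic invariant measures with opposite non-zero magnetisation. Such results are well established for Ising and percolation lattice models […] but so far not in the continuum limit."

### 1.3 Results

Put $\gamma=3$ if $d=2$ and $\gamma=2$ if $d=3$.

**Theorem 1 (sharpness).**

(a) For $h>0$, the limit $M=M(\mu,h)=\lim_LM_L(\mu,h)$ exists, is finite, and satisfies
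$$h\le(\mu-\mu_c)M+\tfrac32\lambda M^3 .$$
The spontaneous magnetisation $m^*(\mu)=M(\mu,0+)$ vanishes for $\mu>\mu_c$, and
$$m^*(\mu)^2\ge\frac{2(\mu_c-\mu)}{3\lambda}\qquad\text{for all }\mu<\mu_c .$$

(b) For all $\mu<\mu_c$,
$$\liminf_{L\to\infty}\nu_L\big[(L^{-d}X)^2\big]\ge\frac{\mu_c-\mu}{3\lambda}.$$

(c) We have $\chi_L\to\chi$ pointwise and $\chi(\mu_c)=\infty$. For $0<\mu-\mu_c\le1$,
$$(\mu-\mu_c)^{-1}\le\chi(\mu)\le C(\mu-\mu_c)^{-\gamma}.$$

(d) For each $\mu>\mu_c$ there are $C,\theta>0$ such that, for all $L$ and all smooth $f,g$,
$$|\nu_L[\varphi(f)\varphi(g)]|\le Ce^{-\theta\operatorname{dist}(\operatorname{supp}f,\operatorname{supp}g)}\|f\|_2\|g\|_2 .$$

Part (d), the lower bound in (c), and the vanishing of $m^*$ above $\mu_c$ are essentially classical. They are included to complete the picture.

**Theorem 2 (coexistence).** For every $\mu<\mu_c$, the dynamical $\Phi^4_d$ model on $\mathbb R^d$ has two invariant probability measures $\nu^\pm$, exchanged by $\varphi\mapsto-\varphi$. They are invariant and ergodic under translations, and
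$$\nu^\pm[\varphi(f)]=\pm m\int f,\qquad m^2\ge\frac{\mu_c-\mu}{3\lambda}.$$

For $d=2$, this and [BDW] show that $\mu_c$ is exactly the threshold for uniqueness of the invariant measure.

Next let $G^\varepsilon$ be the two-point function on $\varepsilon\mathbb Z^d$ with free boundary conditions. Put $\chi^\varepsilon=\int G^\varepsilon$ and $\mu_c^\varepsilon=\inf\{\mu:\chi^\varepsilon(\mu)<\infty\}$. Let $r_c(g)$ be the corresponding critical value of $r$ for the Hamiltonian $\sum[\frac12\varphi(-\Delta\varphi)+\frac g4\varphi^4+\frac r2\varphi^2]$ on $\mathbb Z^d$.

**Theorem 3 (convergence of critical points).** As $\varepsilon\to0$, we have $\mu_c^\varepsilon\to\mu_c$, and $\chi^\varepsilon(\mu)\to\chi(\mu)$ for every $\mu$. As $g\downarrow0$,
$$r_c(g)=-\frac3{4\pi}\,g\log\frac1g+c_2\,g+o(g)\qquad(d=2),$$
$$r_c(g)=-3C_*\,g+\frac3{8\pi^2}\,g^2\log\frac1g+c_3\,g^2+o(g^2)\qquad(d=3).$$
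Here $C_*=(-\Delta_{\mathbb Z^3})^{-1}(0,0)$. With $\mu_c$ taken at $\lambda=1$, the constants are $c_2=\mu_c-\frac3{4\pi}\log32$ and $c_3=\mu_c+\frac3{4\pi}+6s$, where $s$ is defined in (19).

The skeleton inequalities of [BFS] give the upper bounds on $r_c$ with errors $O(g)$ and $O(g^2)$ respectively. The existence of $c_d$ is assumed in numerical and perturbative work such as [SL, PeV]. I know of no earlier proof.

I do not prove that $m^*(\mu_c)=0$, and I do not classify all invariant measures.

### 1.4 Method

We use the lattice approximation, studied for the dynamical $\Phi^4_3$ model by Zhu and Zhu [ZZ]. The *ferromagnetic* lattice model, extended to the torus by trigonometric interpolation, converges to the continuum model once its mass is shifted by an exactly computed constant. For $d=3$ this constant includes a finite aliasing correction. In our notation, that correction comes from the part of $\int(C_1^\varepsilon)^3$ in which the three momenta add up to a nonzero reciprocal lattice vector. It therefore contributes to $c_3$.

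Since the counterterm only translates $\mu$, a lattice inequality that is invariant under such translations survives the limit. We prove

$$M^{\varepsilon,L}(\mu,h)\ \ge\ h\,\chi^{\varepsilon,L}\Big(\mu+\tfrac32\lambda\,M^{\varepsilon,L}(\mu,h)^2\Big)\qquad(h\ge0),\tag{2}$$

where $M^{\varepsilon,L}$ and $\chi^{\varepsilon,L}$ are the lattice versions of $M_L$ and $\chi_L$. This is an integrated form of the inequality of [ABF].

The other main step is a lower bound on $-\partial_\mu\chi$ that is uniform in $\varepsilon$. For $d=3$ it follows from the Aizenman–Graham inequality [AG] and the infrared bound. For $d=2$ that argument just fails. We repair it with a Harnack-type estimate and the Sobolev inequality.

## 2. Notation and quoted results

Constants $C$ may depend on $d$, $\lambda$ and a stated range of parameters, but never on $\varepsilon$ or $L$. Write $\langle A;B\rangle$ for the covariance, and let $p^{\varepsilon,L}(\mu,h)=L^{-d}\log\int e^{-H}d\varphi$. At $h=0$ put
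$$G(x)=G^{\varepsilon,L}_\mu(x)=\langle\varphi_0\varphi_x\rangle,\qquad B=\int G^2 .$$
Let $C_t$ be the kernel of $(-\Delta+t)^{-1}$ on $\Lambda$, and let $\omega(k)\asymp|k|^2$ be the symbol of $-\Delta$.

**Classical lattice facts** (see [FFS] and [ADC, §5]). Besides the Griffiths, Ginibre and FKG inequalities, we use the following.

- *Lebowitz.* At $h=0$ the fourth cumulant $U$ is nonpositive. Hence $0\le-\partial_\mu G\le G*G$, and $1/\chi^{\varepsilon,L}$ is nondecreasing and 1-Lipschitz in $\mu$.
- *GHS.* $M^{\varepsilon,L}$ is concave in $h\ge0$. Hence $M^{\varepsilon,L}\le h\chi^{\varepsilon,L}$ and $p^{\varepsilon,L}(\mu,h)-p^{\varepsilon,L}(\mu,0)\le\frac12h^2\chi^{\varepsilon,L}$.
- *Infrared bound.* If $L/\varepsilon$ is even, then $\hat G(k)\le1/\omega(k)$ for $k\ne0$.
- *Messager–Miracle-Solé.* $G^\varepsilon(x)\le G^\varepsilon(y)$ whenever $|x|_\infty\ge d|y|_\infty$.
- *Simon–Lieb.* Fix $\varepsilon$ and suppose $\chi^\varepsilon(\mu)<\infty$. Then $G^{\varepsilon,L}\to G^\varepsilon$ pointwise, with exponential decay uniform in $L$. Together with Griffiths' inequality, this gives $\chi^{\varepsilon,L}\to\chi^\varepsilon$ for all $\mu$.

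We also quote three results about the continuum limit.

**(A) Fixed volume.** For fixed $L,\mu$ and $h=0$, the trigonometric interpolation of $\varphi$ converges in law to $\nu_L$ as $\varepsilon\to0$.

See [GRS] for $d=2$ and [P] for $d=3$. The dynamical proof is in [ZZ, HM], combined with [GH] as in [CGW, §6.4]. Theorems 1 and 2 need (A) only along $\varepsilon=2^{-j}$.

Since $\langle X^4\rangle\le3\langle X^2\rangle^2$, (A) and the Paley–Zygmund inequality show that $\chi^{\varepsilon,L}(\mu)$ is bounded in $\varepsilon$. By GHS, so are the exponential moments of $X$. Thus $\chi^{\varepsilon,L}\to\chi_L$ and $M^{\varepsilon,L}\to M_L$. The moments of smeared fields converge as well, since by Griffiths' inequality they are controlled by those of $X$.

**(B) Large mass** [BD, §4, "Small scale, all couplings"]. There are $\mu_0\ge1$ and $A<\infty$ such that, for all $\varepsilon$ and $L$,
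$$\int_{\mu_0}^\infty\|G^{\varepsilon,L}_t-C_t\|_1\,dt\le A .$$

In [BD] the mass is parametrised by $1/t$, and the counterterm differs from ours by a bounded amount. This is harmless, because $\|C_t-C_{t+b}\|_1=O(t^{-2})$ for bounded $b$. After increasing $\mu_0$ by one, we also have $\chi^{\varepsilon,L}(\mu_0)\le A+1$.

**(C) Dynamics.** This is used only for Theorem 2.

(i) The stationary torus dynamics is reversible. For bounded smooth cylinder functions $\Psi$,
$$\mathbb E\big(\Psi(\varphi_t)-\Psi(\varphi_0)\big)^2\le2t\sup\|D\Psi\|_{L^2}^2 .\tag{3}$$
For the lattice dynamics (1) this follows from the spectral theorem. For $d=3$ it passes to the limit by convergence of the lattice dynamics; see [ZZ, ZZ2] and [CGW, §6.4]. For $d=2$ the Dirichlet form is identified in [RZZ].

(ii) The measures $\nu_L$ are tight in a weighted Besov space on which the dynamics on $\mathbb R^d$ is well posed, with paths continuous in $\mathcal S'$. Torus solutions converge to the solution on $\mathbb R^d$ when their initial data converge. See [MW, BDW] for $d=2$ and [DHYZ, §2] for $d=3$.

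Some authors use counterterms that depend on $L$. This replaces $\mu$ by a sequence $\mu_L\to\mu$, which by monotonicity does not affect our argument.

## 3. Three lemmas for Ising models

Consider a zero-field Ising model on a finite set $\mathcal V$ with couplings $K_{uv}\ge0$. Write $\langle xy\cdots\rangle$ for $\langle\sigma_x\sigma_y\cdots\rangle$. Points may coincide. A subscript $S$ denotes the model restricted to $S\subset\mathcal V$, and such a correlation is defined to be zero unless all its points lie in $S$.

We use random currents [A], in the style of [DT]. A current $\mathbf n$ has weight $w(\mathbf n)=\prod K_{uv}^{\mathbf n_{uv}}/\mathbf n_{uv}!$, and $\partial\mathbf n$ is its set of vertices of odd degree. For a function or event $f$ of $\mathbf n_1+\mathbf n_2$, put
$$[P,Q;f]=Z^{-2}\sum_{\partial\mathbf n_1=P,\ \partial\mathbf n_2=Q}w(\mathbf n_1)w(\mathbf n_2)f,\qquad Z=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n).$$
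Lists of sources are read modulo 2. Connections and clusters $\mathcal C_x$ refer to $\mathbf n_1+\mathbf n_2$. We use two rules.

- *Switching.* On the event $x\leftrightarrow y$, one may add $xy$ to both source sets. The same holds if $\mathbf n_2$ and the connection are restricted to a subset of $\mathcal V$.
- *Factorisation.* With $S=\mathcal V\setminus D$,
$$[P,Q;\mathcal C_x=D]=[P\cap D,Q\cap D;\mathcal C_x=D]\,\langle P\cap S\rangle_S\langle Q\cap S\rangle_S .$$

Aizenman's identity $U(o,u,v,b)=-2[ou,vb;o\leftrightarrow b]$ gives
$$W(o,u;v,b):=\langle ou\rangle\langle vb\rangle+\tfrac12U(o,u,v,b)=[ou,vb;o\nleftrightarrow b]\ge0 .$$
By the definition of $U$,
$$\langle ob;uv\rangle=W(o,u;v,b)+W(o,v;u,b)\ge|\langle ou\rangle\langle vb\rangle-\langle ov\rangle\langle ub\rangle| .\tag{4}$$

We also need the Simon–Lieb inequality in the following form. For $o\in S$,
$$\langle ox\rangle\le\langle ox\rangle_S+\sum_{u\in S,\,v\notin S}\langle ou\rangle_SK_{uv}\langle vx\rangle .\tag{5}$$
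To see this, take $\partial\mathbf n_1=ox$ and a sourceless $\mathbf n_2$ on $S$. By switching, the pairs with $o\leftrightarrow x$ inside $S$ contribute $\langle ox\rangle_S$. Every other pair satisfies $\sum_{u\in S,v\notin S}\mathbf n_1(uv)\mathbf 1\{o\leftrightarrow u\text{ inside }S\}\ge1$. Remove one unit from $\mathbf n_1(uv)$ and switch $ou$ inside $S$ to obtain (5).

The first lemma is a one-sided form of the inequality of [AG]. We shall see that it also contains the inequality of [ABF].

**Lemma 4.** Summing over ordered pairs $(u,v)$,
$$-\tfrac12U(o,x,y,b)\le\langle ox\rangle\langle oy\rangle\langle ob\rangle+\sum_{u,v}K_{uv}\langle vx\rangle\langle vy\rangle\,W(o,u;v,b).$$

*Proof.* Let $S=\mathcal V\setminus\mathcal C_b$ and $T=\mathcal V\setminus\mathcal C_o$. By factorisation,
$$-\tfrac12U=\langle ox\rangle\langle yb\rangle-W(o,x;y,b)=[\emptyset,yb;\langle ox\rangle-\langle ox\rangle_S].$$
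By switching, the event $o\notin S$ contributes $\langle ox\rangle\langle oy\rangle\langle ob\rangle$. On the event $o\in S$, apply (5). The coefficient of $K_{uv}\langle vx\rangle$ is then
$$\begin{aligned}[\emptyset,yb;\langle ou\rangle_S\mathbf 1_{v\notin S}]&=[ou,yb;\,o\nleftrightarrow b,\ v\leftrightarrow b]\\&=[ouvb,yv;\,o\nleftrightarrow b,\ v\leftrightarrow b]\\&=[ou,\emptyset;\langle vb\rangle_T\langle yv\rangle_T].\end{aligned}$$
By Griffiths' inequality this is at most $\langle yv\rangle[ou,\emptyset;\langle vb\rangle_T]=\langle yv\rangle W(o,u;v,b)$. ∎

The next lemma also follows from the much deeper monotonicity theorem of [CJN].

**Lemma 5.** For points labelled $o,b,1,2,3,y$, and with $\{i,j,k\}=\{1,2,3\}$,
$$\langle ob;123y\rangle\le\sum_{i=1}^3\Big(\langle jk\rangle\langle ob;iy\rangle+2\langle iy\rangle\langle ob;jk\rangle\Big).$$

*Proof.* By switching, the left side equals $[ob123y,\emptyset;o\nleftrightarrow b]$. The disjoint clusters $\mathcal C_o$ and $\mathcal C_b$ each contain an odd number of the labels $1,2,3,y$. So one of them contains exactly one.

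Let $E_o(q)$ be the event that $o\nleftrightarrow b$ and that $q$ is the only one of these labels in $\mathcal C_o$. Define $E_b(q)$ likewise. On $E_o(i)$, either $E_b(y)$ occurs or $j\leftrightarrow b$ for some $j\ne i$. Hence $\{o\nleftrightarrow b\}$ is covered by $E_o(y)$, the events $E_o(i)\cap\{j\leftrightarrow b\}$ with $i\ne j$, and the same events with $o$ and $b$ exchanged.

Let $T=\mathcal V\setminus\mathcal C_o$. By the Lebowitz and Griffiths inequalities, $E_o(y)$ has weight
$$[oy,\emptyset;\langle b123\rangle_T]\le\sum_i\langle jk\rangle W(o,y;i,b).$$
After switching $jb$, the event $E_o(i)\cap\{j\leftrightarrow b\}$ has weight
$$[oi,\emptyset;\langle ky\rangle_T\langle jb\rangle_T]\le\langle ky\rangle W(o,i;j,b).$$
Add these bounds and their images under the exchange of $o$ and $b$, and use the identity in (4). ∎

The third lemma is a version of the unfolding inequality of [LPS].

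**Lemma 6.** Consider a double cover of the weighted graph $\mathcal V$, in which $x$ has lifts $x,x'$. Then
$$\langle ox\rangle\le\langle ox\rangle_{\rm cover}+\langle ox'\rangle_{\rm cover}.$$

*Proof.* Put $s_x=(\sigma_x+\sigma_{x'})/2$ and $t_x=(\sigma_x-\sigma_{x'})/2$. Exactly one of the two is nonzero. The two lifts of an edge contribute $2K_{uv}(s_us_v+\eta_{uv}t_ut_v)$, with signs $\eta_{uv}$ determined by the cover.

The set $D=\{s\ne0\}$ therefore has law proportional to $Z_DZ^\eta_{D^c}$. Here $Z$ and $Z^\eta$ are Ising partition functions with couplings $2K$ and $2\eta K$. Given $D$, the mean of $s_os_x$ is an increasing function of $D$ that does not depend on $\eta$.

For $v\notin D$, the ratio
$$Z_{D\cup\{v\}}/Z_D=2\Big\langle\cosh\sum_{u\in D}2K_{uv}\sigma_u\Big\rangle_D$$
increases with $D$, by Griffiths' inequality. So $Z_DZ_{D^c}$ satisfies the FKG lattice condition.

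Ginibre's inequality gives $|\langle uv\rangle^\eta|\le\langle uv\rangle$, so $Z^\eta/Z$ decreases in each coupling. Hence $Z^\eta_{D^c}/Z_{D^c}$ increases with $D$. By FKG, $\langle s_os_x\rangle$ is at least its value for $\eta\equiv1$, which is the case of two independent copies. This is the claim. ∎

## 4. Inequalities that do not see the cutoff

At $h=0$ define
$$F(z)=\tfrac12\langle X^2;\varphi_0\varphi_z\rangle\ge0,\qquad\text{so that}\qquad F(0)=-\partial_\mu\chi^{\varepsilon,L}.$$
In this section and in Section 6 we abbreviate $\chi=\chi^{\varepsilon,L}$ and $M=M^{\varepsilon,L}$.

**Proposition 7.** For all $\varepsilon,L,\mu$ and $h\ge0$,
$$M\le h\,\partial_hM-3\lambda M^2\,\partial_\mu M,\tag{6}$$
$$\chi^2\le(1+3\lambda B)F(0),\tag{7}$$
$$\tfrac12\langle X^2;\varphi_z^3\varphi_0\rangle_{h=0}\le3G(0)F(z)+6G(z)F(0),\tag{8}$$
$$F(z)\ge\tfrac12\chi\,\|G-G(\cdot-z)\|_1 .\tag{9}$$
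Moreover, for $L'=2^kL$,
$$G^{\varepsilon,L}(x)\le\sum_{y\equiv x\bmod L}G^{\varepsilon,L'}(y).\tag{10}$$
If $\chi^\varepsilon<\infty$, the right side of (10) is at most $\sum_{j\in\mathbb Z^d}G^\varepsilon(x+jL)$. In particular $\chi^{\varepsilon,L}\le\chi^\varepsilon$.

*Proof.* The model has nearest-neighbour coupling $J=\varepsilon^{d-2}$, field $\varepsilon^dh$, and single-site weight $e^{-g\varphi^4/4-r\varphi^2/2}$, with $g=\varepsilon^d\lambda$ and some $r\in\mathbb R$.

Following Simon and Griffiths [SG], replace each site by a block of $N$ Ising spins and put
$$\varphi_x=\alpha\sum_i\sigma_{x,i},\qquad \alpha=(3gN^3)^{-1/4}.$$
Couple spins in the same block by $K_N=N^{-1}-r\alpha^2$, which is positive for large $N$. Couple spins in adjacent blocks by $J\alpha^2$, and apply the field $\varepsilon^dh\alpha$. As $N\to\infty$, all moments of $\varphi$ converge to those of the lattice model.

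The average spin in the block at $x$ is $\zeta\varphi_x$, where $\zeta=(N\alpha)^{-1}$. We have
$$\zeta\to0,\qquad \zeta^2K_N\alpha^{-2}\to3g .\tag{11}$$

*Proof of (8)–(10).* Lemma 5, Lemma 6 and the two linear inequalities contained in (4) are multilinear in the spins. They therefore hold for $\varphi$. Integrating Lemma 5 over $o$ and $b$ gives (8). Integrating (4) first over $b$ and then over $o$ gives (9).

Doubling one side of the torus at a time gives (10). For the last claims, apply (10) with $L'$ in place of $L$ and let the larger torus grow.

*Proof of (7).* Average Lemma 4 over $o,x,y,b$ in their blocks and divide by $\zeta^4$. By exchangeability within blocks, the average of $\langle vx\rangle$ is $\zeta^2\langle\varphi_z\varphi_x\rangle$, where $z$ is the block of $v$.

The first term on the right is then $O(\zeta^2)$. So is the total contribution of pairs $u,v$ in different blocks. For pairs in the same block we may add the diagonal $u=v$, because $W\ge0$. By (4) and (11), the limit $N\to\infty$ is
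$$-U(o,x,y,b)\le3\lambda\int G(z-x)G(z-y)\langle\varphi_o\varphi_b;\varphi_z^2\rangle\,dz .$$
Now $F(0)=\chi^2+\frac12\iint U(o,0,0,b)\,do\,db\ge\chi^2-3\lambda BF(0)$.

*Proof of (6).* Represent the field by a ghost vertex $\mathfrak g$, and take $x=y=b=\mathfrak g$ in Lemma 4. All spins have the same mean $m$. Directly from the definitions,
$$U(o,\mathfrak g,\mathfrak g,\mathfrak g)=-2m,\qquad W(o,u;\mathfrak g,\mathfrak g)=\langle\sigma_o;\sigma_u\rangle_h,\qquad W(o,\mathfrak g;v,\mathfrak g)=0 .$$
With (4), this gives the inequality of [ABF]:
$$m\le m^3+\varepsilon^dh\alpha\sum_u\langle\sigma_o;\sigma_u\rangle_h+m^2\sum_{\{u,v\}}K_{uv}\langle\sigma_o;\sigma_u\sigma_v\rangle_h .$$
Here $m=\zeta\langle\varphi_0\rangle_h$. Average over $o$ in its block, divide by $\zeta$, and use (11). The limit is
$$M\le h\langle\varphi_0;X\rangle_h+\tfrac32\lambda M^2\int\langle\varphi_0;\varphi_z^2\rangle_h\,dz,$$
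which is (6). ∎

**Proof of (2).** The map $h\mapsto M(\mu,h)$ is an odd diffeomorphism of $\mathbb R$. Write its inverse as $h=m\,\psi(\mu,m)$. Then $\psi$ is smooth and $\psi(\mu,0)=1/\chi(\mu)$. Also
$$\partial_hM=(\psi+m\,\partial_m\psi)^{-1}>0,\qquad \partial_\mu M=-m\,\partial_\mu\psi\,\partial_hM .$$
For $m>0$, inequality (6) thus becomes the linear inequality
$$\partial_m\psi\le3\lambda m\,\partial_\mu\psi .$$
Hence $m\mapsto\psi(\mu'-\frac32\lambda m^2,m)$ is nonincreasing for each $\mu'$. Taking $\mu'=\mu+\frac32\lambda M^2$ gives $h/M\le1/\chi(\mu')$. ∎

## 5. Uniform control of the volume dependence

The pressure $p^{\varepsilon,L}(\mu,h)$ is nonincreasing in $L$. Indeed, as a function of the number $n$ of sites along one side, the partition function is $\operatorname{Tr}T^n$ for a positive semidefinite trace-class transfer operator $T$. The quantity $(\operatorname{Tr}T^n)^{1/n}$ is nonincreasing in $n$. Let $p^\varepsilon=\lim_Lp^{\varepsilon,L}$.

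**Lemma 8.** Fix $\underline\mu\in\mathbb R$ and $K<\infty$. If $\mu\ge\underline\mu$, $\chi^\varepsilon(\mu)\le K$ and $L\ge2$, then
$$p^{\varepsilon,L}(\mu,0)-p^\varepsilon(\mu,0)\le CL^{-d},\qquad \chi^\varepsilon(\mu)-\chi^{\varepsilon,L}(\mu)\le CL^{-d/2}.$$

*Proof.* Let $L'=2^kL$. Rescaling $\varphi$ by $t^{-1/2}$ shows that $p^{\varepsilon,L}(t,0)-p^{\varepsilon,L'}(t,0)\to0$ as $t\to\infty$. Since $\partial_\mu p=-\frac12G(0)$, Proposition 7 gives
$$p^{\varepsilon,L}(\mu,0)-p^{\varepsilon,L'}(\mu,0)=\frac12\int_\mu^\infty\big(G_t^{\varepsilon,L}(0)-G_t^{\varepsilon,L'}(0)\big)dt\le\frac12\int_\mu^\infty\sum_{j\ne0}G^\varepsilon_t(jL)\,dt .$$

Put $\ell=L/(2d)$. The cubes $\ell(j+[-\frac12,\frac12)^d)$, $j\neq0$, are disjoint, lie in $\{|y|_\infty\ge\frac16\}$, and have lattice volume at least $(\ell/2)^d$. On the $j$-th cube, $G^\varepsilon_t\ge G^\varepsilon_t(jL)$ by Messager–Miracle-Solé. Therefore
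$$\sum_{j\ne0}G_t^\varepsilon(jL)\le CL^{-d}\int_{|y|_\infty\ge1/6}G_t^\varepsilon(y)\,dy .$$
For $t\le\mu_0$ the last integral is at most $K$. Its integral over $t\ge\mu_0$ is bounded, by (B), Fatou's lemma and the identity $\int|y|^2C_t^\varepsilon(y)\,dy=2d/t^2$. This proves the first estimate.

For the second, (2), GHS and the bound $-\partial_\mu\chi\le\chi^2$ give, on any torus,
$$M^{\varepsilon,L'}(\mu,h)\ge h\chi^{\varepsilon,L'}(\mu)-\tfrac32\lambda K^4h^3 .$$
Integrate in $h$ and let $L'\to\infty$. Using $p^{\varepsilon,L}\ge p^\varepsilon$ and the first estimate, we get
$$\tfrac12h^2\chi^{\varepsilon,L}\ge p^{\varepsilon,L}(\mu,h)-p^{\varepsilon,L}(\mu,0)\ge p^\varepsilon(\mu,h)-p^\varepsilon(\mu,0)-CL^{-d}\ge\tfrac12h^2\chi^\varepsilon-Ch^4-CL^{-d}.$$
Take $h^2=L^{-d/2}$. ∎

**Lemma 9.** For $(\mu,h)$ in a compact set and $L\ge2$, we have $|M^{\varepsilon,L}|\le C$. If $d=2$, there is also a constant $\kappa\ge1$ such that
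$$\mu+a_\varepsilon+3\lambda G(0)\le\kappa,\qquad \|G-C_\kappa\|_\infty\le C.\tag{12}$$

*Proof.* Consider the convex functions
$$q^{\varepsilon,L}(\mu,h)=p^{\varepsilon,L}(\mu,h)-p^{\varepsilon,2}(\mu_0,0)+\tfrac12(\mu-\mu_0)G^{\varepsilon,2}_{\mu_0}(0).$$
The function $q^{\varepsilon,2}$ and its $\mu$-derivative vanish at $(\mu_0,0)$. By Lebowitz, $\partial_\mu^2q^{\varepsilon,2}(\mu,0)\le B/2$.

On the torus of side 2, $\chi$ is bounded locally uniformly in $\mu$, by (A). By Parseval and the infrared bound, so is $B$. With GHS, this shows that $q^{\varepsilon,L}\le q^{\varepsilon,2}\le C$ on compact sets. On the other hand, Lemma 8 gives $q^{\varepsilon,L}(\mu_0,0)\ge-C$.

A family of convex functions that is bounded above on every compact set, and bounded below at one point, is locally uniformly bounded and Lipschitz. The bound on $\partial_hq$ is the bound on $M$. The bound on $\partial_\mu q$ gives $G(0)\le G^{\varepsilon,2}_{\mu_0}(0)+C$.

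Now let $d=2$. The infrared bound gives $G^{\varepsilon,2}_{\mu_0}(0)\le C_1^\varepsilon(0)+C$. This proves the first part of (12).

For real $f$, integration by parts gives
$$\langle\varphi(f)\,\partial_fH\rangle=\|f\|_2^2,\qquad\langle(\partial_fH)^2\rangle=\langle\partial_f^2H\rangle\le\int f(-\Delta+\kappa)f .$$
Cauchy–Schwarz with $f=\cos(k\cdot x)$ yields $\hat G(k)\ge(\omega(k)+\kappa)^{-1}$. So $G-C_\kappa$ is positive definite, and
$$\|G-C_\kappa\|_\infty=G(0)-C_\kappa(0)\le C+C_1^\varepsilon(0)-C_\kappa^\varepsilon(0)\le C .\qquad∎$$

## 6. Uniform growth of the susceptibility

**Proposition 10.** Let $\mu<\mu'$ lie in a fixed compact interval. Let $L\ge3$ with $L/\varepsilon$ even. Then
$$\mu'-\mu\le C\Big(\chi^{\varepsilon,L}(\mu')^{-1}+\chi^{\varepsilon,L}(\mu')^{-1/\gamma}\Big)+3\lambda L^{-d}\chi^{\varepsilon,L}(\mu).\tag{13}$$

*Proof.* Since $F(0)=-\partial_\mu\chi$, it suffices to prove and then integrate
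$$1\le F(0)\big(C\chi^{-2}+C\chi^{-1-1/\gamma}+3\lambda L^{-d}\big).\tag{14}$$

**The case $d=3$.** Parseval and the infrared bound give
$$B\le L^{-3}\chi^2+L^{-3}\sum_{k\ne0}\min(\chi,C|k|^{-2})^2\le L^{-3}\chi^2+C\chi^{1/2}.$$
So (7) implies (14).

**The case $d=2$.** The same argument gives only $B\le L^{-2}\chi^2+C\chi$, which is not enough. We use (9) instead, in the spirit of the bound on surface tension in [LP]. Since (9) is empty at $z=0$, we first compare $F(0)$ with $F$ at distances of order one.

*Step 1: a Harnack-type estimate.* Integration by parts in $\varphi_z$ against $(X^2-\langle X^2\rangle)\varphi_0$ gives
$$(-\Delta+\mu+a_\varepsilon)F(z)+\tfrac\lambda2\langle X^2;\varphi_z^3\varphi_0\rangle=\chi\ge0 .$$
By (8), (12) and $F\ge0$,
$$(-\Delta+\kappa+1)F\ge F-6\lambda F(0)\,G .$$
Integrate against the positive kernel $C_{\kappa+1}$. This gives
$$\int C_{\kappa+1}F\le\Big(1+6\lambda\int C_{\kappa+1}G\Big)F(0)\le CF(0).$$
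The last step uses (12) and the uniform bounds on $C_\kappa$ and $C_{\kappa+1}$ in $L^1\cap L^2$.

Put
$$\mathcal N(z)=\|G-G(\cdot-z)\|_1,\qquad D=\int_{|z|_\infty\le1}\mathcal N(z)\,dz .$$
By the local central limit theorem, $C_{\kappa+1}(z)\ge c>0$ for $|z|_\infty\le1$. So (9) gives
$$D\le CF(0)/\chi .\tag{15}$$

*Step 2: the Sobolev inequality.* Let $g(j)=\int_{j+[0,1)^2}G$ for $j\in(\mathbb Z/L\mathbb Z)^2$. The function $\mathcal N$ is subadditive. Averaging $\mathcal N(e_i)\le\mathcal N(z)+\mathcal N(e_i-z)$ over $z\in[0,1)^2$ gives $\mathcal N(e_i)\le2D$. Hence $\|\nabla g\|_{\ell^1}\le4D$.

On the two-dimensional discrete torus, $\|g-\bar g\|_{\ell^2}\le C\|\nabla g\|_{\ell^1}$, where $\bar g$ is the mean and $C$ is independent of $L$. Thus
$$\|g\|_{\ell^2}^2\le L^{-2}\chi^2+CD^2 .$$

By (12), $G$ is the sum of a uniformly bounded function and a function bounded in $L^1\cap L^2$. Hence $\|G-G(\cdot-z)\|_2^2\le C(1+\mathcal N(z))$. The difference $B-\|g\|_{\ell^2}^2$ is the sum of the variances of $G$ over the unit squares, so
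$$B-\|g\|_{\ell^2}^2\le\int_{|z|_\infty\le1}\|G-G(\cdot-z)\|_2^2\,dz\le C(1+D).$$
Together with (15), this yields
$$B\le L^{-2}\chi^2+C+CF(0)^2/\chi^2 .$$

*Step 3: conclusion.* Insert this bound in (7):
$$1\le F(0)\big(C\chi^{-2}+3\lambda L^{-2}\big)+\big(CF(0)\chi^{-4/3}\big)^3 .$$
Since $\min(1,y^3)\le y$ for $y\ge0$, (14) follows with $\gamma=3$. ∎

## 7. Proofs of Theorems 1 and 3

### 7.1 The limits in $\varepsilon$ and $L$ commute

Fix $\mu$ and $K\ge A+1$. We claim that, for $L\ge2$,
$$\min(\chi^\varepsilon(\mu),K)-CL^{-d/2}\le\chi^{\varepsilon,L}(\mu)\le\chi^\varepsilon(\mu).\tag{16}$$
The upper bound holds for all $L$, by Proposition 7. If $\chi^\varepsilon(\mu)\le K$, the lower bound is Lemma 8. Otherwise, continuity of $1/\chi^\varepsilon$ gives $\mu'>\mu$ with $\chi^\varepsilon(\mu')=K$. We then apply Lemma 8 at $\mu'$ and use monotonicity in $\mu$.

In (16) let $\varepsilon\to0$, then $L\to\infty$, then $K\to\infty$. This gives
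$$\limsup_\varepsilon\chi^\varepsilon\le\liminf_L\chi_L\le\sup_L\chi_L\le\liminf_\varepsilon\chi^\varepsilon .$$
Hence
$$\lim_{\varepsilon\to0}\chi^\varepsilon(\mu)=\lim_{L\to\infty}\chi_L(\mu)=\chi(\mu)\quad\text{in }(0,\infty].\tag{17}$$

The reciprocals of all these susceptibilities are 1-Lipschitz, so they converge locally uniformly. In particular $u=1/\chi$ is 1-Lipschitz. It vanishes on $(-\infty,\mu_c)$, so
$$u(\mu)\le(\mu-\mu_c)_+ .\tag{18}$$

### 7.2 Proof of Theorem 1

**(a)** Along a subsequence of $\varepsilon$, the functions $q^{\varepsilon,L}$ of Lemma 9 converge for every $L\ge2$. Their limits $q_L$ are nonincreasing in $L$ and locally uniformly bounded. Therefore
$$\int_0^hM_L(\mu,h')\,dh'=q_L(\mu,h)-q_L(\mu,0)$$
converges as $L\to\infty$.

The functions $M_L(\mu,\cdot)$ are concave and locally uniformly bounded on $(0,\infty)$. So they are locally equicontinuous, and the limit of their integrals determines every limit point. Hence they converge to a finite limit $M$.

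Now pass to the limit in (2) and use (18):
$$h\le M\,u\big(\mu+\tfrac32\lambda M^2\big)\le M\big(\mu-\mu_c+\tfrac32\lambda M^2\big)_+ .$$
Since $h>0$, the last bracket is positive. This proves the stated inequality and shows that $M^2>2(\mu_c-\mu)/(3\lambda)$. Let $h\downarrow0$. For $\mu>\mu_c$, the bound $M\le h\chi$ gives $m^*=0$.

**(b)** Let $\varepsilon\to0$ in (13) with $1/\varepsilon$ even. Then (13) holds for $\chi_L$, for every $L\ge3$. Take $\mu'=\mu_c$ and let $L\to\infty$. By (17) and (18), $\chi_L(\mu_c)\to\infty$. So $\mu_c-\mu\le3\lambda\liminf_LL^{-d}\chi_L(\mu)$.

**(c)** Only the upper bound remains. In (13) for $\chi_L$, take $\mu_c<\mu<\mu'\le\mu_c+1$. Let $L\to\infty$ and then $\mu\downarrow\mu_c$. Since $u(\mu')\le1$, we obtain $\mu'-\mu_c\le Cu(\mu')^{1/\gamma}$.

**(d)** By (17), for small $\varepsilon$ we have $\chi^{\varepsilon,L}(\mu)\le K:=\chi(\mu)+1$ for all $L$. As in [BD], we integrate down from infinite mass. For $0<\theta\le1$ put
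$$E(t)=\int\big(\cosh(\theta|x_1|)-1\big)G_t^{\varepsilon,L}(x)\,dx,$$
where $|x_1|$ is the distance from $x_1$ to $L\mathbb Z$.

Reflection symmetry and the triangle inequality give
$$\int\cosh(\theta|x_1|)\,G*G\le\Big(\int\cosh(\theta|x_1|)\,G\Big)^2 .$$
By Lebowitz, it follows that $-E'\le(2\chi^{\varepsilon,L}+E)E$.

For large $t$, Griffiths' inequality gives $G_t\le C_{t+a_\varepsilon}$. Expanding the resolvent in $1/t$, we find
$$\limsup_{t\to\infty}t^2E(t)\le2\varepsilon^{-2}(\cosh\theta\varepsilon-1)\le2\theta^2 .$$
Let $\rho(t)=\max(t,\mu_0)^{-2}$. By (B), $\int_{\mu_0}^\infty|\chi^{\varepsilon,L}(t)-t^{-1}|\,dt\le A$. Integrating the differential inequality therefore gives, for $t\ge\mu$,
$$\frac{E(t)}{\rho(t)}\le2\theta^2\exp\Big(2A+2K(\mu_0-\mu)_++\int_t^\infty E\Big).$$

Choose $\theta$ so small that the right side is less than 1 when $\int_t^\infty E$ is replaced by $\int_\mu^\infty\rho$. This choice is independent of $\varepsilon$ and $L$. Then $E<\rho$ for large $t$, and there can be no largest $t\ge\mu$ with $E(t)=\rho(t)$. So $E(\mu)\le1$.

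The same holds for each coordinate, so $\int e^{\theta|x|_\infty}G\le C$. Young's inequality and the limit $\varepsilon\to0$ give (d). ∎

### 7.3 Proof of Theorem 3

Equation (17) gives $\chi^\varepsilon\to\chi$, and hence $\limsup\mu_c^\varepsilon\le\mu_c$.

Suppose that $\mu_c^\varepsilon<\mu<\mu_c$ along a sequence $\varepsilon\to0$. Apply (13) with $\mu'=\mu_c$, and let $L\to\infty$ through even values. Since $\chi^\varepsilon(\mu)<\infty$,
$$\mu_c-\mu\le C\big(\chi^\varepsilon(\mu_c)^{-1}+\chi^\varepsilon(\mu_c)^{-1/\gamma}\big).$$
The right side tends to zero by (17) and (18), a contradiction. So $\mu_c^\varepsilon\to\mu_c$.

Rescaling the field by $\varepsilon^{(d-2)/2}$ gives
$$r_c(\lambda\varepsilon^{4-d})=\varepsilon^2(\mu_c^\varepsilon+a_\varepsilon).$$
By Griffiths' inequality, $r_c$ is nonincreasing.

For $d=2$, we have the standard expansion $C_1^\varepsilon(0)=\frac1{4\pi}\log(32/\varepsilon^2)+o(1)$. With $\lambda=1$, this gives the claim along $g=n^{-2}$. Consecutive values of $g$ differ by $O(g^{3/2})$, so monotonicity gives it for all $g$.

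For $d=3$, there is a constant $s$ such that
$$C_1^\varepsilon(0)=\frac{C_*}\varepsilon-\frac1{4\pi}+o(1),\qquad\int(C_1^\varepsilon)^3=\frac1{16\pi^2}\log\frac1\varepsilon+s+o(1).\tag{19}$$
The first expansion is standard. For the second, the Green function of $-\Delta+\varepsilon^2$ on $\mathbb Z^3$ equals $e^{-\varepsilon|x|}/(4\pi|x|)+O(|x|^{-2})$, uniformly in $\varepsilon$. The error in its cube is $O(|x|^{-4})$, so dominated convergence applies.

Put
$$e(g)=g^{-2}\Big(r_c(g)+3C_*g-\frac3{8\pi^2}g^2\log\frac1g\Big).$$
For each integer $\lambda$, the sequence $e(\lambda/n)$ converges as $n\to\infty$. It contains $e(1/n)$ as a subsequence, so its limit is $c_3$. Consecutive points $g=\lambda/n$ are $(1+o(1))g^2/\lambda$ apart. Monotonicity of $r_c$ then gives
$$\limsup_{g\downarrow0}|e(g)-c_3|\le3C_*/\lambda .$$
Let $\lambda\to\infty$. ∎

## 8. Proof of Theorem 2

Let $\nu$ be a limit point of $(\nu_L)$. It is even and translation invariant. By (C) and Skorokhod's representation, the stationary two-time laws on the tori converge along the same subsequence. So $\nu$ is invariant for the dynamics on $\mathbb R^d$, and the process started from $\nu$ satisfies (3).

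Decompose $\nu$ into translation-ergodic components, and let $\pi(\varphi)$ be the component of $\varphi$.

*Almost every component is invariant.* For a bounded smooth cylinder function $\Psi$, let $\Psi_R$ be the average of its translates over $[0,R]^d$. Its gradient is $O(R^{-d})$ and is supported in a set of volume $O(R^d)$. By (3),
$$\mathbb E\big(\Psi_R(\varphi_t)-\Psi_R(\varphi_0)\big)^2\le C_\Psi\,tR^{-d}.$$
By the ergodic theorem, $\Psi_R(\varphi)\to\pi(\varphi)[\Psi]$ in $L^2(\nu)$. Applying this to a countable separating family of functions $\Psi$ gives $\pi(\varphi_t)=\pi(\varphi_0)$ almost surely.

Conditioning on $\pi(\varphi_0)=\varrho$ is thus the same as conditioning on $\pi(\varphi_t)=\varrho$. Under this conditioning, both $\varphi_0$ and $\varphi_t$ have law $\varrho$. So almost every $\varrho$ is invariant at all rational times, and by continuity of paths at all times.

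*Some components are magnetised.* Let $f\in C_c^\infty$ with $f\ge0$ and $\int f=1$. The Fourier modes are uncorrelated under $\nu_L$. Keeping only the zero mode gives
$$\nu_L[\varphi(f)^2]\ge L^{-d}\chi_L .$$
We also have $\nu_L[\varphi(f)^4]\le3\nu_L[\varphi(f)^2]^2$. With tightness, this shows that the second moments are bounded and converge along the subsequence. Theorem 1(b) now gives
$$\nu[\varphi(f)^2]\ge\frac{\mu_c-\mu}{3\lambda}.$$

Replace $f$ by the average of its translates over $[0,R]^d$ and let $R\to\infty$. Writing $\varrho[\varphi(f)]=m(\varrho)\int f$, we obtain
$$\nu\big[m(\pi)^2\big]\ge\frac{\mu_c-\mu}{3\lambda}.$$

Since $\nu$ is even, for almost every $\varrho$ both $\varrho$ and its image under $\varphi\mapsto-\varphi$ are invariant. Choose such a $\varrho$ with $m(\varrho)^2\ge(\mu_c-\mu)/(3\lambda)$. It and its image are the measures $\nu^\pm$. ∎

## References

CMP stands for *Communications in Mathematical Physics*.

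- [A] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, CMP 86 (1982).
- [ABF] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, J. Stat. Phys. 47 (1987).
- [ADC] M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models, Ann. Math. 194 (2021).
- [AG] M. Aizenman, R. Graham, On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions, Nucl. Phys. B 225 (1983).
- [BD] R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, arXiv:2202.02295.
- [BDW] R. Bauerschmidt, B. Dagallier, H. Weber, Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.
- [BFS] D. Brydges, J. Fröhlich, A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, CMP 91 (1983).
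- [CGW] A. Chandra, T. Gunaratnam, H. Weber, Phase transitions for $\varphi^4_3$, arXiv:2006.15933.
- [CJN] F. Camia, J. Jiang, C. Newman, Monotonicity of Ursell functions in the Ising model, CMP 401 (2023).
- [DHYZ] P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
- [DT] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, CMP 343 (2016).
- [FFS] R. Fernández, J. Fröhlich, A. Sokal, *Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory*, Springer, 1992.
- [FSS] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, CMP 50 (1976).
- [GH] M. Gubinelli, M. Hofmanová, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, CMP 384 (2021).
- [GJ] J. Glimm, A. Jaffe, $\varphi^4_2$ quantum field model in the single-phase region, Phys. Rev. D 10 (1974).
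- [GJS] J. Glimm, A. Jaffe, T. Spencer, Phase transitions for $\varphi^4_2$ quantum fields, CMP 45 (1975).
- [GRS] F. Guerra, L. Rosen, B. Simon, Boundary conditions for the $P(\varphi)_2$ Euclidean field theory, Ann. Inst. H. Poincaré A 25 (1976).
- [HM] M. Hairer, K. Matetski, Discretisations of rough stochastic PDEs, arXiv:1511.06937.
- [LP] J. Lebowitz, C.-E. Pfister, Surface tension and phase coexistence, Phys. Rev. Lett. 46 (1981).
- [LPS] Y. Liu, R. Panis, G. Slade, The torus plateau for the high-dimensional Ising model, arXiv:2405.17353.
- [MR] O. McBryan, J. Rosen, Existence of the critical point in $\varphi^4$ field theory, CMP 51 (1976).
- [MW] J.-C. Mourrat, H. Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, Ann. Probab. 45 (2017).
- [P] Y. M. Park, Convergence of lattice approximations and infinite volume limit in the $(\lambda\varphi^4-\sigma\varphi^2-\tau\varphi)_3$ field theory, J. Math. Phys. 18 (1977).
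- [PeV] A. Pelissetto, E. Vicari, Critical mass renormalization in renormalized $\varphi^4$ theories in two and three dimensions, arXiv:1508.00989.
- [PV] C. Panagiotis, W. Veitch, Subcritical sharpness for real-valued spin models, arXiv:2605.31344.
- [RZZ] M. Röckner, R. Zhu, X. Zhu, Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications, J. Funct. Anal. 272 (2017).
- [SG] B. Simon, R. Griffiths, The $(\varphi^4)_2$ field theory as a classical Ising model, CMP 33 (1973).
- [SL] D. Schaich, W. Loinaz, An improved lattice measurement of the critical coupling in $\varphi^4_2$ theory, arXiv:0902.0045.
- [ZZ] R. Zhu, X. Zhu, Lattice approximation to the dynamical $\Phi^4_3$ model, Ann. Probab. 46 (2018).
- [ZZ2] R. Zhu, X. Zhu, Dirichlet form associated with the $\Phi^4_3$ model, arXiv:1703.09987.
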